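\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\Var}{Var}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}\ }

\begin{document}

\title[Cover times for random surfaces]{Cover Times for the Brownian Sphere\\ and for Liouville Quantum Gravity}
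\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC_\eps$ be the time that Brownian motion on the Brownian sphere of unit area needs to pass within distance $\eps$ of every point. We prove that $\cC_\eps/(\log\eps)^2\to72/\pi$ in probability. More precisely, with probability tending to one,
\[
\sqrt{2\pi\cC_\eps}=12\log\tfrac1\eps-\tfrac52\log\log\tfrac1\eps+O\big(\log\log\log\tfrac1\eps\big).
\]
This is one case of an expansion, with explicit coefficients, for the $\gamma$-Liouville quantum gravity sphere and every $\gamma\in(0,2)$. The proof applies a truncated second moment method to one linear combination of the circle averages of the field and the square roots of the local times of the path.
\end{abstract}

\maketitle

\section{Introduction}

We determine the first two terms in the asymptotics of the cover time for the canonical random surfaces of two-dimensional quantum gravity.

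\subsection{Covering the Brownian sphere}
For a continuous path $X$ in a compact metric space, the $\eps$-cover time $\cC_\eps$ is the first time $t$ at which every point lies within distance $\eps$ of $X[0,t]$. For Brownian motion on a smooth closed surface of unit area, Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that $\cC_\eps/(\log\eps)^2\to2/\pi$. Belius and Kistler \cite{BK} found the next term on the flat torus:
\begin{equation}\label{smooth}
\sqrt{2\pi\cC_\eps}=2\log\tfrac1\eps-\big(\tfrac12+o(1)\big)\log\log\tfrac1\eps .
\end{equation}
Belius, Rosen and Zeitouni \cite{BRZ} proved tightness on the round sphere. Dembo, Rosen and Zeitouni \cite{DRZ} recently obtained a limit law on the torus; see \cite{LS,Zh} for lattice versions.

All these results concern spaces in which balls of equal radius look alike. A surface chosen uniformly at random has no such homogeneity. Le Gall \cite{LG} and Miermont \cite{Mi} showed that uniform quadrangulations converge to the \emph{Brownian sphere}, or Brownian map, a random metric measure space of Hausdorff dimension $4$. Miller and Sheffield \cite{MS} gave it a conformal structure, and hence a Brownian motion. Its natural clock is that of the Liouville Brownian motion of Garban, Rhodes and Vargas \cite{GRV} and Berestycki \cite{Be}. Up to time change, this process is the limit of random walks on Poisson--Voronoi tessellations \cite{GMS}, and two-sided bounds on its heat kernel are proved in \cite{AKKM}.

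How long does this Brownian motion take to cover the surface? The corresponding question for the continuum random tree is studied in \cite{ACMM}, but for the Brownian sphere we know of no earlier determination even of the leading term. One can combine \cite{DPRZ} with the optimal H\"older exponents of the conformal embedding \cite[Theorem 1.7]{DFGPS}. This gives the order $(\log\eps)^2$, with a constant somewhere between $0.23$ and $2246$. Our first theorem gives the constant and the correction to it.

\begin{theorem}\label{thm-map}
For Brownian motion on the Brownian sphere of unit area, started from a point sampled from the area measure,
\[
\lim_{\eps\to0}\frac{\cC_\eps}{(\log\eps)^2}=\frac{72}{\pi}\qquad\text{in probability.}
\]
Moreover, there is a constant $C$ such that, with probability tending to one,
\[
\Big|\sqrt{2\pi\cC_\eps}-12\log\tfrac1\eps+\tfrac52\log\log\tfrac1\eps\Big|\le C\log\log\log\tfrac1\eps .
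\]
\end{theorem}

On a smooth surface, the leading term is the mean hitting time of one $\eps$-ball times the logarithm of the number of balls. That rule fails here. There are about $\eps^{-4}$ balls, and a typical one has conformal size about $\eps^6$, so the rule predicts $24/\pi$. The true value is three times larger, because the last balls to be reached have atypically small conformal size.

\subsection{Liouville quantum gravity spheres}
Fix $\gamma\in(0,2)$. The unit area $\gamma$-quantum sphere \cite{DMS,DKRV,AHS} is described by a random distribution $\Phi$ on the Riemann sphere $\widehat\C$. It carries an area measure $\mu_\Phi$ of mass one and a metric $D_\Phi$ \cite{GM1,GM2}, whose Hausdorff dimension is denoted by $d_\gamma$. The properties of these objects that we use are stated in Sections \ref{sec-upper} and \ref{sec-sphere}.

Let $W$ be an independent Brownian motion, with generator $\frac12\Delta$, for the round metric of area one on $\widehat\C$. Let $\Theta$ be its additive functional with Revuz measure $\mu_\Phi$. Liouville Brownian motion is $X=W\circ\Theta^{-1}$. Equivalently, it is the diffusion with Dirichlet form $\frac12\int|\nabla f|^2$ on $L^2(\mu_\Phi)$, so it does not depend on the embedding. We measure its cover time in the metric $D_\Phi$. Probabilities refer to the joint law of the surface and the path.

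\begin{theorem}\label{thm-lqg}
Let $\gamma\in(0,2)$, and start Liouville Brownian motion on the unit area $\gamma$-quantum sphere from a point sampled from $\mu_\Phi$. There is a constant $C=C(\gamma)$ such that, with probability tending to one as $\eps\to0$,
\begin{equation}\label{main}
\Big|\sqrt{2\pi\cC_\eps}-\frac{4d_\gamma}{4-\gamma^2}\log\tfrac1\eps+\frac{4+\gamma^2}{2(4-\gamma^2)}\log\log\tfrac1\eps\Big|\le C\log\log\log\tfrac1\eps .
\end{equation}
\end{theorem}

For $\gamma^2=8/3$ one has $d_\gamma=4$, and the surface is the Brownian sphere, up to a deterministic factor in the metric \cite{MS,GM1}. Thus Theorem \ref{thm-lqg} contains Theorem \ref{thm-map}. Formally setting $\gamma=0$ and $d_\gamma=2$ returns the coefficients in \eqref{smooth}.

\subsection{An overview of the proof}
Throughout the paper,
\begin{equation}\label{const}
Q=\frac2\gamma+\frac\gamma2>2,\qquad \xi=\frac{\gamma}{d_\gamma},\qquad \alpha=\frac4Q,\qquad \beta=\sqrt{4-\alpha^2},\qquad z(L)=\frac{\alpha L-\log L}{\beta}.
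\end{equation}
With $\eps=e^{-\xi L}$, the claim \eqref{main} reads $\sqrt{2\pi\cC_\eps}=z(L)+O(\log\log L)$.

We first replace the path, run for time $z^2/2\pi$, by a Poisson process of Brownian excursions in a disc. Two processes are then attached to the circles of radius $e^{-t}$ around a point: the average $h_t$ of the field and the square root $R_t$ of the local time. Roughly speaking, the point is the center of an uncovered $\eps$-ball if $R_T=0$ and $h_T\ge QT-L$ for some $T$. The depth $T$ is not prescribed, and about $\sqrt L$ values of $T$ contribute. The cheapest way to meet both conditions is for $h$ to rise at speed $\alpha$ while $R$ falls at speed $\beta$.

As in \cite{DPRZ}, we constrain the behavior on many concentric circles before taking a second moment. The constraint is a barrier of the type introduced by Bramson \cite{Br} and applied to cover times in \cite{BK}. Separate barriers for $h$ and $R$ would cost too much, so we impose a single barrier on
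\[
V_t=\alpha h_t+\beta(z-R_t)-4t .
\]
Two targets may have different depths. We handle them by treating their union as one set of known capacity and applying Kac's moment formula.

Section \ref{sec-upper} sets up the problem in the disc and proves the upper bound there. Section \ref{sec-lower} derives the lower bound in the disc from moment estimates, which are proved in Sections \ref{sec-first} and \ref{sec-second}. Section \ref{sec-sphere} transfers both bounds to the sphere and proves Theorem \ref{thm-lqg}. Section \ref{sec-compl} contains a corollary and some questions.

The letters $c,C$ denote positive constants that depend only on $\gamma$ and may change from line to line. The parameter $L$ is always large, and ``with high probability'' means with probability tending to one.

\section{Local time estimates and the upper bound in a disc}\label{sec-upper}

Let $\D$ be the unit disc, $K=\{|x|\le1/8\}$ and $K'=\{|x|\le1/4\}$. We use the M\"obius invariant metric $\rho(x,y)=|x-y|/|1-x\bar y|$ and the Green function $G=-\log\rho$. We call $G(x,y)$ the \emph{level} of $y$ seen from $x$. For $t>0$, the set
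\[
B(x,t)=\{y\in\D:G(x,y)\ge t\}
\]
is a closed disc. Let $\nu_{x,t}$ be harmonic measure from $x$ on its boundary. Then
\begin{equation}\label{pot}
\int G(y,\cdot)\,d\nu_{x,t}=t\wedge G(x,y).
\end{equation}
We write $G(\nu,\nu')=\iint G\,d\nu\,d\nu'$. For each integer $T$ we fix a maximal $e^{-T}$-separated subset $X_T$ of $(K,\rho)$, so that $|X_T|\asymp e^{2T}$. Note that $B(x,T)\subset K'$ for $x\in K$ and $T\ge5$.

Let $h$ be the Gaussian free field (GFF) on $\D$ with covariance $G$, and let $h_t(x)$ be its average against $\nu_{x,t}$. By \eqref{pot}, $t\mapsto h_t(x)$ is a standard Brownian motion.

We use the following facts about the metric \cite{GM1,GM2}. If $h'$ is a GFF plus a continuous function on an open set, then $D_{h'}$ is a length metric which induces the Euclidean topology. Its internal metric on an open subset is the metric of the restricted field. Adding a continuous function $g$ to the field multiplies the length element by $e^{\xi g}$. For a deterministic conformal map $\phi$, almost surely $D_{h'}(\phi\,\cdot,\phi\,\cdot)=D_{h'\circ\phi+Q\log|\phi'|}$. Finally, let $h^\C$ be the whole-plane GFF with mean zero on the unit circle. By \cite[Theorem 1.8]{DFGPS}, the diameter of $\{|y|\le1/e\}$ in the internal metric of $D_{h^\C}$ on $\D$ has finite moments of every order below $4d_\gamma/\gamma^2$.

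\begin{lemma}\label{lem-metric}
For $x\in K$ and $t\ge2$ there are functions $Y^\pm=Y^\pm(x,t)$ of $h$, independent of $(h_s(x))_{s\le t}$, such that $\E e^{2Y^+}\le C$, $\PP(Y^-\ge-C)\ge1/2$, and
\[
\diam_{D_h}B(x,t+1)\le e^{\xi(h_t(x)-Qt+Y^+)},\qquad D_h\big(x,\partial B(x,t)\big)\ge e^{\xi(h_t(x)-Qt+Y^-)} .
\]
\end{lemma}

\pf{Lemma \ref{lem-metric}}
Let $\psi$ be an automorphism of $\D$ with $\psi(0)=x$, and set $\tilde h=(h\circ\psi)(e^{-t}\,\cdot)-h_t(x)$ on $\D$. By \eqref{pot}, $\tilde h$ is independent of $(h_s(x))_{s\le t}$. Let $e^{\xi Y^+}$ be a large constant times the $D_{\tilde h}$-diameter of $\{|y|\le1/e\}$. Let $e^{\xi Y^-}$ be a small constant times the $D_{\tilde h}$-distance from $0$ to $\{|y|=1/2\}$. Since $\log|\psi'|$ is uniformly bounded, the two displayed inequalities hold.

Take an independent Gaussian harmonic function $\mathfrak h$ on $\D$, with $\mathfrak h(0)=0$, such that $h\circ\psi+\mathfrak h$ has the law of $h^\C|_\D$. By scale invariance, $\tilde h+\mathfrak h(e^{-t}\,\cdot)$ has that law too. Its metric differs from $D_{\tilde h}$ by a factor of at most $e^{\xi S}$, where $S=\sup_{|y|\le e^{-2}}|\mathfrak h(y)|$. This gives the bound on $Y^-$. Since $S$ is independent of $\tilde h$ and $2/\xi<4d_\gamma/\gamma^2$, it also gives $\E e^{2Y^+}\,\E e^{-2S}\le C$. \qed

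\medskip
Let $\bn$ be the Brownian excursion measure in $\D$ \cite[Section 5.2]{La}. Up to time parametrization, it is reversible and M\"obius invariant. Given $x$, identify $\D\setminus\{x\}$ conformally with a half-infinite cylinder whose coordinates are the level and an angle. In the clock of this cylinder, the level is distributed under $\bn$ according to It\^o's measure on positive excursions. We normalize so that the mass of excursions reaching $t$ is $1/(2t)$. The angle is an independent Brownian motion on the circle with a uniform starting point.

Let $\Pi_z$ be a Poisson process of trajectories with intensity $z^2\bn$, independent of $h$. We also write $\Pi_z$ for the union of the traces, and call a set \emph{vacant} if it is disjoint from $\Pi_z$. For compact $A\subset\D$,
\begin{equation}\label{vac}
\PP(A\text{ is vacant})=e^{-z^2\capa(A)/2},\qquad \capa(A)^{-1}=\min_\nu G(\nu,\nu),
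\end{equation}
where $\nu$ ranges over probability measures on $A$. In particular $\capa B(x,t)=1/t$. Conditioning on the vacancy of $A$ amounts to deleting the trajectories that hit $A$.

Let $\ell_t(x)$ be the total local time of the trajectories at level $t$ seen from $x$, and set
\[
R_t(x)=\sqrt{\ell_t(x)},\qquad V_t(x)=\alpha h_t(x)+\beta\big(z-R_t(x)\big)-4t .
\]
By the Ray--Knight theorem \cite[Chapter XI]{RY}, $t\mapsto R_t(x)$ is a Bessel process of dimension $0$ started at $z$. Thus $V_0(x)=0$, and
\begin{equation}\label{laplace}
\E e^{-\lambda\ell_t(x)}=\exp\big(-\lambda z^2/(1+2\lambda t)\big),\qquad\lambda\ge0 .
\end{equation}

Write $\ell^\nu$ for the additive functional of a trajectory with potential $2\int G(y,\cdot)\,d\nu$. The local time at level $t$ corresponds to $\nu=\nu_{x,t}$. For a compact, possibly empty, set $A$, let $G_A$ be the Green function of $\D\setminus A$. Let $f_A(y)$ be the probability that Brownian motion from $y$ exits $\D$ without hitting $A$. Kac's moment formula \cite{FP} and the reversibility of $\bn$ give
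\begin{equation}\label{kac}
\int(\ell^\nu)^p\,\mathbf 1_{\{\text{avoid }A\}}\,d\bn=p!\,2^{p-1}\int f_A(y_1)\prod_{i=1}^{p-1}G_A(y_i,y_{i+1})\,f_A(y_p)\prod_{i=1}^p\nu(dy_i).
\end{equation}

\begin{lemma}\label{lem-local}
Let $t\ge1$ and let $A\subset\D$ be compact.
\begin{itemize}
\item[(a)] $\E e^{V_t(x)}\le C\sqrt t\,e^{-2t}$.
\item[(b)] If $\rho(x,x')\le\eta e^{-t}$, then $\Var(h_t(x)-h_t(x'))\le2\eta$ and
\[
\E\big[\,|\ell_t(x)-\ell_t(x')|\;\big|\;A\text{ is vacant}\big]\le3z^2\sqrt\eta .
\]
\item[(c)] If $A$ lies in the interior of $B(x,t)$ and $f_A\le F$ on $\partial B(x,t)$, then
\[
\E\big[e^{\beta R_t(x)}\;\big|\;A\text{ is vacant}\big]\le C\sqrt{1+tF}\,\exp\big(\beta zF+\beta^2tF/2\big).
\]
\end{itemize}
\end{lemma}

\pf{Lemma \ref{lem-local}}
If a random variable $Z$ satisfies $\PP(Z\ge y)\le e^{-y^2/2\sigma}$ for all $y\ge0$, then
\begin{equation}\label{subg}
\E e^{\beta Z}\le1+\beta\sqrt{2\pi\sigma}\,e^{\beta^2\sigma/2}.
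\end{equation}
By \eqref{laplace} and Chernoff's bound, this applies to $Z=z-R_t(x)$ with $\sigma=t$. Since $\alpha^2+\beta^2=4$, part (a) follows.

For (b), put $\nu=\nu_{x,t}-\nu_{x',t}$. On $\partial B(x',t)$ we have $G(x,\cdot)\ge t-\eta$, so \eqref{pot} gives $G(\nu,\nu)\le2\eta$. This is the variance bound. By \eqref{kac}, $\int(\ell^\nu)^2d\bn\le8\eta$. The trajectories that hit one of the two discs have $\bn$-mass at most $1/t\le1$, so $\int|\ell^\nu|\,d\bn\le3\sqrt\eta$. The conditioning only deletes trajectories, and (b) follows.

For (c), the potential \eqref{pot} equals $t$ on $A$. Hence $\int G_A(y,\cdot)\,d\nu_{x,t}=tf_A(y)\le tF$ for $y\in\partial B(x,t)$, and \eqref{kac} is at most $p!\,F^2(2tF)^{p-1}$. By the exponential formula for Poisson processes,
\[
\log\E\big[e^{\lambda\ell_t(x)}\;\big|\;A\text{ is vacant}\big]\le\frac{\lambda z^2F^2}{1-2\lambda tF},\qquad0\le\lambda<\frac1{2tF}.
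\]
For $r\ge zF$, choose $\lambda$ with $1-2\lambda tF=zF/r$. The conditional probability of $\{R_t(x)\ge r\}$ is then at most $\exp(-(r-zF)^2/2tF)$. Now apply \eqref{subg}. \qed

\medskip
The choice of $\alpha$ and $\beta$ in \eqref{const} leads to the following identity. If $w=QT-L+y$, then
\begin{equation}\label{ident}
\frac{z^2+w^2}{2T}=2T+\beta z-\alpha L+\alpha y+\frac{(z-\beta T)^2+(w-\alpha T)^2}{2T}.
\end{equation}
We also recall that a Brownian bridge of length $n$ from $a\ge0$ to $b\ge0$ stays positive with probability
\begin{equation}\label{ballot}
1-e^{-2ab/n}.
\end{equation}

\begin{proposition}\label{prop-upper}
Let $z=z(L)+3\beta^{-1}\log\log L$. With high probability, every point of $K$ is within $D_h$-distance $e^{-\xi L}$ of $\Pi_z\cap K'$.
\end{proposition}

\pf{Proposition \ref{prop-upper}}
For $T\ge3$ and $x\in X_{T+3}$, call $(x,T)$ \emph{bad} if
\begin{equation}\label{bad}
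B(x,T+3)\text{ is vacant}\qquad\text{and}\qquad h_T(x)-QT+Y^+(x,T)\ge-L .
\end{equation}
Suppose that $u\in K$ violates the conclusion. Pick $x_n\in X_n$ with $u\in B(x_n,n)$, and let $n\ge5$ be minimal such that $B(x_n,n)$ has $D_h$-diameter at most $e^{-\xi L}$. This disc is vacant. With high probability no disc $B(x,5)$, $x\in X_5$, is vacant, so we may assume $n>5$. Since $1+2e<e^2$, the disc $B(x_n,n-2)$ contains $B(x_{n-1},n-1)$, and so has diameter greater than $e^{-\xi L}$. By Lemma \ref{lem-metric}, $(x_n,n-3)$ is bad. It therefore suffices to exclude bad pairs.

The first event in \eqref{bad} has probability $e^{-z^2/(2T+6)}$. The second has probability at most $Ce^{2T-2QT+2L}$, by Markov's inequality. Since $Q>2$, a union bound excludes all $T\notin[c_1L,C_1L]$, for suitable constants $c_1,C_1$. From now on $T$ lies in this interval.

Let $q=\lceil10\log L\rceil$. For $x\in K$ and an integer $t$, choose $x^{(t)}\in X_{t+q}$ with $\rho(x,x^{(t)})\le L^{-10}e^{-t}$. Let $\Omega$ be the event that, for all integers $1\le t\le C_1L$,
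\[
V_t(x')\le23\log L\ \text{ for all }x'\in X_{t+q},\qquad |h_t(x)-h_t(x^{(t)})|\le1\ \text{ for all }x\in\textstyle\bigcup_TX_{T+3}.
\]
By Lemma \ref{lem-local}(a) and (b), $\PP(\Omega^c)\le CL^{-3/2}+e^{CL}e^{-L^{10}/4}$.

Fix $(x,T)$. On $\Omega$, at least one of the following two events occurs, where $t$ ranges over the integers in $[1,T]$:
\[
\Omega_1=\Big\{\max_t|\ell_t(x)-\ell_t(x^{(t)})|>1\Big\},\qquad\Omega_2=\Big\{\max_tV_t(x)\le24\log L\Big\}.
\]
Both are independent of $Y^+(x,T)$. Let $\PP^y$ be the law given that $B(x,T+3)$ is vacant and that $h_T(x)=QT-L+y$. We claim that
\begin{equation}\label{upballot}
\PP^y(\Omega_1\cup\Omega_2)\le C(\log L+|y|)^2/L .
\end{equation}
Lemma \ref{lem-local}(b) gives $\PP^y(\Omega_1)\le CL^{-2}$. Under $\PP^y$, the process $R=R(x)$ is the Doob transform of the Bessel process by $\exp(-R_t^2/2(T+3-t))$. Until it is absorbed at $0$, it therefore has drift
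\[
-\frac1{2R_t}-\frac{R_t}{T+3-t}.
\]
Let $R^*$ solve the equation with the same driving noise and without the first drift term. Then $R^*$ is a Brownian bridge from $z$ to $0$ of length $T+3$, and $R\le R^*\vee0$. Outside an event of probability $C/L$, we have $\min R^*\ge-C\log L$, by \eqref{ballot}, and $|R^*_T|\le C\log L$. In that case
\[
R_t\le z(1-t/T)+\omega'_t+C\log L,\qquad h_t(x)=(t/T)h_T(x)+\omega''_t\qquad(t\le T),
\]
where $\omega',\omega''$ are independent standard bridges on $[0,T]$. The process $\omega=(\alpha\omega''-\beta\omega')/2$ is also a standard bridge. Since $\alpha h_T(x)+\beta z-4T\ge\alpha y-\log L$, we obtain
\[
V_t(x)\ge2\omega_t-\alpha|y|-C\log L .
\]
Outside another event of probability $C/L$, the oscillation of $\omega$ on each unit interval is at most $\log L$. Then $\Omega_2$ forces $\max\omega\le C(\log L+|y|)$, and \eqref{ballot} proves \eqref{upballot}.

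We now integrate over $y$, using \eqref{ident} and $z^2/(2T+6)\ge z^2/2T-C$. The probability that $\Omega$ occurs and some pair is bad is at most
\[
\frac{Ce^{\alpha L-\beta z}}{L}\sum_{c_1L\le T\le C_1L}\frac{e^{-(z-\beta T)^2/2T}}{\sqrt T}\int_{\mathbb R}e^{-\alpha y}\,(1\wedge e^{2y})\,(\log L+|y|)^2\,dy .
\]
The sum is bounded. The integral is $O((\log L)^2)$ because $0<\alpha<2$. As $e^{\alpha L-\beta z}=L(\log L)^{-3}$, the whole expression is $O(1/\log L)$. \qed

\section{The lower bound in a disc}\label{sec-lower}

In the disc we only show that an uncovered ball exists with a probability that decays slowly in $L$. Section \ref{sec-sphere} amplifies this by using many discs.

\begin{proposition}\label{prop-lower}
Let $z\le z(L)$. With probability at least $c(\log L)^{-14}$, there are $x\in K$ and $T\ge5$ such that $B(x,T)$ is vacant and $D_h(x,\partial B(x,T))\ge e^{-\xi(L+C)}$.
\end{proposition}

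By monotonicity we take $z=z(L)$, here and in Sections \ref{sec-first} and \ref{sec-second}. Set
\[
m=\lceil(\log L)^2\rceil,\qquad\cT=\mathbb Z\cap\big[z/\beta,\;z/\beta+\sqrt L\,\big].
\]
Fix $T\in\cT$ and $x\in X_T$. The event we want to produce is
\[
\cE(x,T)=\big\{B(x,T)\text{ is vacant},\ \ 0\le h_T(x)-(QT-L)\le1\big\}.
\]
The barrier event $\cH(x,T)$ requires $V_k(x)\le v_T(k)$ for all integers $0\le k<T$, where
\[
v_T(k)=\begin{cases}\log m,&k<m,\\-4\log L,&m\le k\le T-m,\\ \log m-\log L,&k>T-m.\end{cases}
\]

One more event will let us separate the middle scales from the others. Put $t_1=3m$ and $t_2=T-3m$, and measure levels from $x$. A \emph{crossing} is a piece of trajectory that runs from level $t_1$ until it hits level $t_1-m$, or from level $t_2$ until it hits level $t_2+m$, without returning to its initial level. Let $\cS(x,T)$ be the event that there are at most $L^5$ crossings and that each lasts at least $m$ units of time in the clock of the cylinder. Define
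\[
\cM(x,T)=\cS(x,T)\cap\Big\{R_{t_1}\ge z/2,\ \ R_{t_2}\ge1,\ \ V_{t_1}\wedge V_{t_2}\ge-m,\ \ \max_{t\in[t_1,t_2]}V_t\le0\Big\},
\]
with $R$ and $V$ evaluated at $x$. We call $(x,T)$ \emph{successful} if $\cE(x,T)$, $\cH(x,T)$ and $\cM(x,T)$ occur and $Y^-(x,T)\ge-C$, with the constant of Lemma \ref{lem-metric}.

For two pairs $(x,T)$ and $(x',T')$ with $T\le T'$, possibly equal, let $k$ be the largest integer in $[0,T-1]$ with $\rho(x,x')\le e^{-k-1}$. It exists because $\rho(x,x')\le1/4$. Put
\begin{equation}\label{kdef}
j=T-k,\qquad j'=T'-k,\qquad\Delta=\frac{(j'-j)^2}{j+j'} .
\end{equation}
The two parts of the next lemma are proved in Sections \ref{sec-first} and \ref{sec-second}.

\begin{lemma}\label{lem-mom}
For $T\in\cT$ and $x\in X_T$,
\begin{equation}\label{mom1}
\PP\big((x,T)\text{ is successful}\big)\ge c\,L^{-1/2}e^{-2T}.
\end{equation}
For two pairs as above,
\begin{equation}\label{mom2}
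\PP(\text{both are successful})\le Ce^{-2(k+j+j')}\times\begin{cases}m^6L^{-1},&k<m,\\L^{-2},&m\le k\le T-m,\\m^4L^{-1/2}e^{-c\Delta},&k>T-m.\end{cases}
\end{equation}
\end{lemma}

\pf{Proposition \ref{prop-lower}}
Let $N$ be the number of successful pairs. By \eqref{mom1}, $\E N\ge c$. For given $T,T',k$ there are at most $Ce^{2T}e^{2j'}=Ce^{2(k+j+j')}$ choices of $(x,x')$. There are $O(L)$ choices of $(T,T')$, so the first two cases of \eqref{mom2} contribute $O(m^7)$ and $O(1)$ to $\E N^2$.

In the third case $j<m$, and $\Delta\ge j'/3$ once $j'\ge3j$. Hence $\sum_{j'\ge j}e^{-c\Delta}\le Cm$. Summing also over $k$ and $T$, this case contributes $O(m^6)$. Therefore
\[
\PP(N\ge1)\ge(\E N)^2/\E N^2\ge cm^{-7}.
\]
By Lemma \ref{lem-metric}, a successful pair has the required properties. \qed

\section{Proof of the cover time expansion on the sphere}\label{sec-sphere}

We embed the quantum sphere so that three independent samples from its area measure lie at $0,1,\infty$. Its field $\Phi$ has the following two properties; see \cite[Theorem 1.1 and Section 2.2]{AHS} and \cite[Proposition A.13]{DMS}.
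\begin{itemize}
\item[(Q1)] The law of $\Phi$ is absolutely continuous with respect to the law of $h^\C+g$, for a random function $g$ that is continuous on $\C\setminus\{0,1\}$.
\item[(Q2)] If three new points are sampled from $\mu_\Phi$ and moved to $0,1,\infty$ by a M\"obius change of coordinates, the new field has the same law as $\Phi$.
\end{itemize}
In Theorem \ref{thm-lqg} we may thus start the motion at $0$. By (Q1), a statement that holds with high probability for $h^\C+g$ also holds with high probability for $\Phi$.

We first check that the Liouville clock can be replaced by the clock of $W$.

\begin{lemma}\label{lem-clock}
Almost surely there is $C_\Phi<\infty$ such that $\E[(\Theta(t)-t)^2\mid\Phi]\le C_\Phi t$ for all $t\ge1$ and all starting points.
\end{lemma}

\pf{Lemma \ref{lem-clock}}
The $\mu_\Phi$-mass of a round disc of radius $r$ is at most $C_\Phi r^c$. Away from $0,1,\infty$ this follows from \cite[Theorem 2.2]{GRV} by local absolute continuity, and (Q2) extends it to the whole sphere. So $\mu_\Phi$ has a bounded logarithmic potential. Given $\Phi$, the mean of $\Theta(1)$ is therefore bounded uniformly in the starting point, and by Kac's formula so is its second moment. For a uniform starting point the mean is $\mu_\Phi(\widehat\C)=1$. The law of $W_n$ approaches the uniform law exponentially fast in total variation, uniformly in $W_0$. Hence the variables $Z_n=\Theta(n+1)-\Theta(n)-1$ satisfy $|\E[Z_nZ_{n'}\mid\Phi]|\le C_\Phi e^{-c|n-n'|}$, and the lemma follows. \qed

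\medskip
Thus $\sqrt{\Theta(t)}-\sqrt t$ is tight as $t\to\infty$. Since $\Theta$ is increasing, a bound of the precision of \eqref{main} on the time $W$ needs to cover a set implies the same bound for $X$, with a larger constant.

A \emph{cap of size} $\delta\le1/2$ is a map $\phi:\D\to\widehat\C$ given by $y\mapsto\delta y$ followed by a rotation of the sphere. Consider the successive excursions of $W$ from $\phi(\{|y|=1/2\})$ to the boundary of $\phi(\D)$, pulled back to $\D$. Let $\tau_i$ be the starting time of the $i$th excursion and $(u_i,u_i')$ its endpoints. Let $\cF_\phi$ be the $\sigma$-field generated by all the endpoints. Let $\cI_n$ be the part of $K'$ visited by the first $n$ excursions.

By rotational symmetry the increments $\tau_{i+1}-\tau_i$ are independent and identically distributed. Moreover, for any starting point,
\begin{equation}\label{cycle}
\E(\tau_2-\tau_1)=\frac{\log2}{\pi},\qquad\E\tau_1+\E(\tau_2-\tau_1)^2\le C\log\frac1\delta .
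\end{equation}
To see this, center the cap at $0$. Then $\log|W|$ is a diffusion with generator $(2\varrho(t))^{-1}\partial_t^2$, where $\varrho$ has exponential tails and $2\pi\int\varrho=1$. Its commute time across an interval of length $\log2$ has mean $2\log2\int\varrho$. The mean hitting time of either circle, from any point, is at most $C\log(1/\delta)$. Kac's inequality $\E_y\sigma^2\le2\,\E_y\sigma\,\sup_{y'}\E_{y'}\sigma$, applied to each of the two hitting times $\sigma$ in a cycle, bounds the second moment.

The next lemma compares $\cI_n$ with the Poisson process. It uses the soft local times of Popov and Teixeira \cite{PT}, which were applied to planar cover times in \cite{CGPV}. We need a version that is conditional on the endpoints.

\begin{lemma}\label{lem-poisson}
Let $n$ be large, $1\le s\le\sqrt n/2$, and $z_\pm^2=2\log2\,(n\pm2s\sqrt n)$. There is an event $\Omega_\phi\in\cF_\phi$, with $\PP(\Omega_\phi^c)\le C/s$, on which the following holds. The conditional law of $\cI_n$ given $\cF_\phi$ can be coupled with $\Pi_{z_-}$ and $\Pi_{z_+}$ so that
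\[
\Pi_{z_-}\cap K'\subset\cI_n\subset\Pi_{z_+}\cap K'
\]
with probability at least $1-Ce^{-s}$. The constants do not depend on $\phi$ or on $W_0$.
\end{lemma}

\pf{Lemma \ref{lem-poisson}}
The \emph{inner part} of a path is the piece between its first and last visits to $K'$, or a symbol $\dagger$ if it misses $K'$. Let $\mathsf p$ be the law of the inner part of Brownian motion started uniformly on $\{|y|=1/2\}$ and stopped on $\partial\D$. The inner parts of the trajectories of $\Pi_z$ that reach $\{|y|=1/2\}$ form a Poisson process of intensity $z^2\mathsf p/(2\log2)$.

Given $\cF_\phi$, the inner parts of the excursions of $W$ are independent. Decomposing at the first and last visits to $K'$ shows that the $i$th one has a density $q(u_i,u_i';\cdot)$ with respect to $\mathsf p$. This density is bounded at $\dagger$. On a path from $y$ to $y'$, the value of $q(u,u';\cdot)$ is a constant multiple of
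\[
P_1(u,y)\,P_2(y',u')/P_3(u,u').
\]
Here $P_1$ is the Poisson kernel of $\D\setminus K'$, $P_2$ is the boundary Poisson kernel between the two boundary circles of this annulus, and $P_3$ is the Poisson kernel of $\D$. These kernels are smooth and positive. Expanding in a Fourier series in $(y,y')$, and adding one term for $\dagger$, we can write
\[
q(u,u';\cdot)=\sum_pc_p\,q_p(u,u')\,e_p(\cdot),\qquad|q_p|\le1,\quad|e_p|\le1,\quad c_p\ge0,\quad\sum_pc_p<\infty .
\]

By conformal invariance, $(u_i,u_i')$ is a Markov chain whose kernel does not depend on $\phi$. It satisfies Doeblin's condition. Under its stationary law $u_i$ is uniform, so the stationary mean of $q(u_i,u_i';\cdot)$ is $1$. Applying the variance bound for Doeblin chains to each $q_p$ gives
\[
\E\Big\|\sum_{i\le n}q(u_i,u_i';\cdot)-n\Big\|_\infty\le C\sqrt n .
\]
Let $\Omega_\phi$ be the event that this norm is at most $s\sqrt n$.

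Now condition on $\cF_\phi$, and take a Poisson process with intensity $\mathsf p\otimes\mathrm{Leb}$ on pairs consisting of an inner part and a positive height. By \cite[Section 4]{PT}, there are independent exponential variables $\zeta_i$ of mean one with the following property. The points on or under the graph of $\sum_{i\le n}\zeta_iq(u_i,u_i';\cdot)$ project to $n$ independent samples from the densities $q(u_i,u_i';\cdot)$. Put
\[
Z=\Big\|\sum_{i\le n}(\zeta_i-1)q(u_i,u_i';\cdot)\Big\|_\infty\le\sum_pc_p\Big|\sum_{i\le n}(\zeta_i-1)q_p(u_i,u_i')\Big| .
\]
Jensen's inequality in $p$ gives $\E[e^{Z/\sqrt n}\mid\cF_\phi]\le C$ for large $n$. On $\Omega_\phi\cap\{Z\le s\sqrt n\}$, the graph lies between the heights $n\pm2s\sqrt n$. This yields the two inclusions. \qed

\pf{Theorem \ref{thm-lqg}}
Write $\eps=e^{-\xi L_0}$.

\emph{Upper bound.} Fix a cap $\phi$ such that the closure of its image avoids $0,1,\infty$. By (Q1) and the Markov property of the GFF, we may assume that $\Phi\circ\phi+Q\log|\phi'|$ is the sum of $h$ and a continuous function on $\D$. Short $D_h$-paths from $K'$ stay in $\{|y|\le1/2\}$. So there is a finite random $C_\Phi$ such that
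\[
D_\Phi(\phi(y),\phi(y'))\le C_\Phi D_h(y,y')
\]
for all $y,y'\in K'$ with $D_h(y,y')$ small enough.

Let $s=\log\log L_0$ and $L=L_0+s$. Let $n$ be minimal such that $z_-\ge z(L)+3\beta^{-1}\log\log L$. Then $\sqrt{2n\log2}\le z(L_0)+Cs$. By Proposition \ref{prop-upper} and Lemma \ref{lem-poisson}, with high probability $W[0,\tau_{n+1}]$ is within distance $C_\Phi e^{-\xi L}\le\eps$ of every point of $\phi(K)$. By \eqref{cycle}, with high probability $\tau_{n+1}\le\pi^{-1}n\log2+s\sqrt n$.

Write $\cC_\eps(A)$ for the time $X$ needs to come within $\eps$ of every point of $A$. We have shown that, with high probability,
\begin{equation}\label{localup}
\sqrt{2\pi\cC_\eps(A)}\le z(L_0)+C\log\log L_0
\end{equation}
for $A=\phi(K)$, where $C$ does not depend on $\phi$. By compactness, \eqref{localup} holds for each deterministic compact $A\subset\C\setminus\{0,1\}$. It also holds for a starting point that depends on $\Phi$. Indeed, it holds for a uniform starting point, and the density of $W_1$ is bounded whatever $W_0$ is.

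Apply \eqref{localup} in the original embedding and in the one provided by (Q2). The six marked points are almost surely distinct. If $A$ is large enough, its two copies therefore cover the surface with probability as close to one as we wish. Hence \eqref{localup} holds for the whole sphere.

\emph{Lower bound.} Now let
\[
\delta=(\log L_0)^{-15},\qquad s=\log(1/\delta),\qquad L=L_0-(Q+4)s .
\]
Choose $\lceil1/\delta\rceil$ caps $\phi_i$ of size $\delta$ whose images have disjoint closures and lie in $\{|y-3|\le1\}$. By (Q1) we may assume that $\Phi=h^\C+g$. The Markov property gives
\[
\Phi\circ\phi_i+Q\log|\phi_i'|=h^i+g_i ,
\]
where the $h^i$ are independent copies of $h$. The function $g_i$ is the sum of $g\circ\phi_i$, of $Q\log|\phi_i'|=-Qs+O(1)$, and of a centered Gaussian harmonic function. On $K'$, this harmonic function has variance $s+O(1)$ and expected supremum $O(1)$. By the Borell--TIS inequality, its minimum on $K'$ is below $-2s$ with probability at most $C\delta^2$. So, with high probability,
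\begin{equation}\label{gi}
g_i\ge-(Q+3)s\quad\text{on }K',\text{ for all }i.
\end{equation}

Let $n$ be maximal such that $z_+\le z(L)$. Then $\sqrt{2n\log2}\ge z(L_0)-Cs$. Call the $i$th cap \emph{open} if there are $x\in K$ and $T\ge5$ such that its first $n$ excursions miss $B(x,T)$ and $D_{h^i}(x,\partial B(x,T))\ge e^{-\xi(L+C)}$.

Condition on the endpoints of all excursions in all the caps. The excursions are then independent, so the caps are open independently of one another. By Proposition \ref{prop-lower} and Lemma \ref{lem-poisson}, on $\Omega_{\phi_i}$ the $i$th cap is open with conditional probability at least $c(\log L_0)^{-14}-C\delta$. By Markov's inequality, at least half of the events $\Omega_{\phi_i}$ occur, except with probability $C/s$. The probability that no cap is open is therefore at most $C/s+e^{-c\log L_0}$, which tends to $0$.

For independent copies $\sigma_i$ of a nonnegative variable $\sigma$, one has
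\[
\PP\Big(\sum_{i\le n}\sigma_i\le n\E\sigma-y\Big)\le\exp\Big(-\frac{y^2}{2n\E\sigma^2}\Big).
\]
Put $t_*=\pi^{-1}n\log2-C_2s\sqrt n$. By \eqref{cycle}, if $C_2$ is large then $\PP(\tau_{n+1}\le t_*)\le\delta^2$ for each cap. So, with high probability, $W$ has begun at most $n$ excursions in each cap by time $t_*$.

When this and \eqref{gi} hold, an open cap contains a point whose $D_\Phi$-distance from $W[0,t_*]$ is at least $e^{-\xi(L+C+(Q+3)s)}>\eps$. Since $\sqrt{2\pi t_*}\ge z(L_0)-C\log\log L_0$, Lemma \ref{lem-clock} completes the proof. \qed

\section{First moment estimates}\label{sec-first}

Fix $T\in\cT$ and $x\in X_T$, and drop $x$ from the notation. Put $n=T-1$, and for $t\in[0,n]$ let
\[
\langle t\rangle=t\wedge(n-t),\qquad\chi(t)=\tfrac52\log L\cdot\min\{1,\langle t\rangle/m\}.
\]

\begin{lemma}\label{lem-bridge}
A standard Brownian bridge $\omega$ on $[0,n]$ satisfies
\[
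\PP\Big(\omega_t\le1-\chi(t)\ \text{ and }\ |\omega_t|\le C\big(1+\langle t\rangle^{2/3}\big)\ \text{ for all }t\Big)\ge c/L .
\]
\end{lemma}

\pf{Lemma \ref{lem-bridge}}
By \eqref{ballot}, $\PP(\max\omega\le1)\ge c/L$. Given this event, $1-\omega$ is a three-dimensional Bessel bridge from $1$ to $1$. It is thus the modulus of a Brownian bridge in $\mathbb R^3$ with random endpoints on the unit sphere. So $|\omega|$ is at most $2$ plus the modulus of a standard bridge in $\mathbb R^3$. It follows that, for large $C$, the set of paths
\[
\Lambda=\Big\{\max\omega\le1,\ \ |\omega_t|\le C(1+\langle t\rangle^{2/3})\text{ for all }t,\ \ |\omega_m|+|\omega_{n-m}|\le C\sqrt m\Big\}
\]
has probability at least $c/L$. By the Cameron--Martin formula,
\[
\PP(\omega+\chi\in\Lambda)=\E\Big[\exp\Big(\frac{5\log L}{2m}(\omega_m+\omega_{n-m})-\frac{25(\log L)^2}{4m}\Big);\ \omega\in\Lambda\Big].
\]
The exponent is bounded on $\Lambda$, because $\log L\le\sqrt m$. For the same reason $\chi(t)\le\frac52\langle t\rangle^{1/2}$, and the lemma follows. \qed

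\medskip
By Girsanov's theorem, the law of the Bessel process on $[0,n]$, restricted to positive paths, has density
\begin{equation}\label{girs}
\Big(\frac{R_0}{R_n}\Big)^{1/2}\exp\Big(-\frac38\int_0^nR_t^{-2}\,dt\Big)\mathbf 1_{\{\min R>0\}}
\end{equation}
with respect to Wiener measure.

\pf{\eqref{mom1}}
First let $R$ be a Brownian motion started at $z$. Condition on
\[
h_n=w\in[QT-L,\,QT-L+1],\qquad R_n=r\in[r_0,r_0+1],
\]
where the constant $r_0$ is chosen below. Then
\[
h_t=(t/n)w+\omega''_t,\qquad R_t=z+(t/n)(r-z)+\omega'_t,
\]
with independent standard bridges $\omega',\omega''$. The bridges $\omega=(\alpha\omega''-\beta\omega')/2$ and $\omega^\perp=(\beta\omega''+\alpha\omega')/2$ are also independent and standard, and
\[
V_t=(t/n)V_n+2\omega_t,\qquad V_n=-\log L+O(1).
\]
By Lemma \ref{lem-bridge}, with probability at least $c/L$ we have, for all $t$,
\begin{equation}\label{good}
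\omega_t\le1-\chi(t),\qquad|\omega_t|+|\omega^\perp_t|\le C_3\big(1+\langle t\rangle^{2/3}\big).
\end{equation}
Here $C_3$ does not depend on $r_0$. Since $(z-r)/n\to\beta$, we can choose $r_0$ so that \eqref{good} implies
\[
R_t\ge1+\beta(n-t)/4\qquad\text{for all }t\le n .
\]
On such paths the density \eqref{girs} is at least $c\sqrt L$.

For large $L$, \eqref{good} also implies $\cH(x,T)$ and the inequalities in $\cM(x,T)$. Indeed, it gives $V_t\le2$ for all $t$, $V_t\le-4\log L$ on $[m,T-m]$, and $V_t\le-\log L+O(1)$ on $[T-m,n]$. It also gives $V_{t_1}\wedge V_{t_2}\ge-\log L-Cm^{2/3}\ge-m$ and $R_{t_1}\ge z-Cm$.

For $T\in\cT$ we have $|z-\beta T|+|w-\alpha T|=O(\sqrt L)$, because $Q-\alpha=\beta^2/\alpha$. By \eqref{ident}, the Gaussian density of $(h_n,R_n)$ at $(w,r)$ is at least
\[
cL^{-1}e^{-(z^2+w^2)/2T}\ge ce^{-2T}.
\]
In the last unit of time, with probability at least $c$, the Bessel process is absorbed and $h_T$ lands in the required interval. Multiplying these factors,
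\[
\PP\big(\cE(x,T),\ \cH(x,T)\text{ and the inequalities in }\cM(x,T)\text{ hold}\big)\ge cL^{-1/2}e^{-2T}.
\]

It remains to impose $\cS(x,T)$. Crossings of each of the two types begin at rate $1/(2m)$ per unit of local time, so their expected number is $z^2/m$. The displacement in level along a crossing is a three-dimensional Bessel process run until it hits $m$. This takes less than $m$ units of time with probability at most $Ce^{-cm}$. Hence $\PP(\cS(x,T)^c)\le CL^{-3}$. Deleting trajectories preserves $\cS(x,T)$, so the same bound holds conditionally on $\cE(x,T)$. By \eqref{vac} and \eqref{ident}, $\PP(\cE(x,T))\le C\sqrt L\,e^{-2T}$. Thus imposing $\cS(x,T)$ removes at most $CL^{-5/2}e^{-2T}$ from the probability above.

Finally, the event $\{Y^-(x,T)\ge-C\}$ is independent of all the other conditions and has probability at least $1/2$. \qed

\section{Second moment estimates}\label{sec-second}

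Fix two pairs $(x,T)$ and $(x',T')$, with $k,j,j',\Delta$ as in \eqref{kdef}. We first keep only the two target events and the barrier at the scale where the pairs separate.

\begin{lemma}\label{lem-two}
Let $\Gamma=\cE(x,T)\cap\cE(x',T')\cap\{V_k(x)\le v_T(k)\}$. Put $\kappa=L^{-1}$ if $k<m$, and $\kappa=L^{-1/2}$ otherwise. Then
\[
\PP(\Gamma)\le C\kappa\,\sqrt{1+k\wedge j}\;L^2e^{v_T(k)}\,e^{-2(k+j+j')}\,e^{-(Q^2/2-2)\Delta}.
\]
\end{lemma}

\pf{Lemma \ref{lem-two}}
The set $A=B(x,T)\cup B(x',T')$ lies in the interior of $B(x,k)$. By the maximality of $k$, either $T=k+1$ or $G(x,x')<k+2$. So \eqref{pot} gives
\begin{equation}\label{cov}
k\le G(\nu_{x,T},\nu_{x',T'})\le T\wedge G(x,x')\le k+2 .
\end{equation}
Let $I$ be the event that $h_T(x)$ and $h_{T'}(x')$ lie in their prescribed unit intervals. By Markov's inequality and the independence of $h$ and $\Pi_z$,
\begin{equation}\label{factor}
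\PP(\Gamma)\le e^{v_T(k)+4k}\;\E\big[e^{\beta(R_k(x)-z)};A\text{ is vacant}\big]\;\E\big[e^{-\alpha h_k(x)};I\big].
\end{equation}
To bound the two expectations, set
\[
\theta=\frac{j'}{j+j'},\qquad J=\frac{jj'}{j+j'},\qquad\sigma=k+J .
\]
Then $j/2\le J\le j$ and $\sigma\asymp L$.

By \eqref{cov}, the measure $\theta\nu_{x,T}+(1-\theta)\nu_{x',T'}$ has energy at most $\sigma+1$. Hence $\capa(A)\ge1/(\sigma+1)$. Suppose that $k\ge1$. Any two points of $B(x,k)$ satisfy $G\ge k-\log2$. The function $1-f_A$ is the potential of a measure on $A$ of mass $\capa(A)$. Therefore, on $\partial B(x,k)$,
\[
f_A\le1-\frac{k-\log2}{\sigma+1}\le F:=\frac{J+2}{\sigma}.
\]
Note that $kF\le k\wedge j+2$. By \eqref{vac} and Lemma \ref{lem-local}(c), the first expectation in \eqref{factor} is at most $C\sqrt{1+k\wedge j}$ times the exponential of
\begin{equation}\label{expR}
-\frac{z^2}{2\sigma}-\frac{\beta zk}{\sigma}+\frac{\beta^2kJ}{2\sigma}
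=\frac{\beta^2k}{2}-\frac{(z+\beta k)^2}{2\sigma}
\le\beta^2\Big(\frac k2+2J\Big)-2\beta z .
\end{equation}
The last step uses $y^2/2\sigma\ge2\beta y-2\beta^2\sigma$. For $k=0$ the same bound follows from \eqref{vac} alone.

For the second expectation, let $\lambda=Q(j'-j)/(j+j')\in[0,Q]$ and
\[
U=2\alpha\big(\theta h_T(x)+(1-\theta)h_{T'}(x')\big)+\lambda\big(h_{T'}(x')-h_T(x)\big).
\]
Since $\theta T+(1-\theta)T'=k+2J$, on $I$ we have
\[
U=8(k+2J)-2\alpha L+Q^2\Delta+O(1).
\]
The increments $h_T(x)-h_k(x)$ and $h_{T'}(x')-h_k(x)$ are independent of $h_k(x)$. They have variances $j$ and $j'$, and their covariance lies in $[0,2]$. As $\theta j=(1-\theta)j'$, it follows that
\[
\Var\big(U-\alpha h_k(x)\big)=\alpha^2(k+4J)+Q^2\Delta+O(1).
\]
Tilting by $e^{U-\alpha h_k(x)}$ does not change covariances. So the tilted probability of $I$ is always at most $CT^{-1/2}$. When $k<m$ it is at most $C/L$, because the covariance matrix of $(h_T(x),h_{T'}(x'))$ then has determinant at least $cL^2$. Hence the second expectation in \eqref{factor} is at most $C\kappa$ times the exponential of
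\begin{equation}\label{exph}
\alpha^2\Big(\frac k2+2J\Big)-8(k+2J)+2\alpha L-\frac{Q^2\Delta}{2}.
\end{equation}

Recall that $\alpha^2+\beta^2=4$ and $\alpha L-\beta z=\log L$. The sum of $4k$, the right side of \eqref{expR}, and \eqref{exph} is therefore
\[
-2k-8J+2\log L-Q^2\Delta/2 .
\]
Substituting $4J=j+j'-\Delta$ gives the lemma. \qed

\medskip
Next we show that the barrier on the middle scales costs a further factor of about $1/L$, whatever is prescribed on the other scales. As in \cite[Lemma 6.3]{DPRZ}, the reason is that a path forgets its angle when it crosses a wide annulus. Let
\[
O(x,T)=\{y\in\D:\ G(x,y)<2m\ \text{ or }\ G(x,y)>T-2m\}.
\]
We say that an event is \emph{determined in} an open set if it depends only on the restriction of $h$ to that set and on the unordered collection of maximal pieces of trajectories in that set.

\begin{lemma}\label{lem-dec}
If $\Gamma'$ is determined in $O(x,T)$, then $\PP(\cM(x,T)\cap\Gamma')\le Cm^2L^{-1}\,\PP(\Gamma')$.
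\end{lemma}

\pf{Lemma \ref{lem-dec}}
We use the cylinder coordinates around $x$ and omit $(x,T)$ from the notation. A \emph{stretch} is a maximal piece of a trajectory with level outside $[t_1,t_2]$. Let $\cR$ be generated by $\ell_{t_1}$, $\ell_{t_2}$ and the unordered collection of the level processes of the stretches. Then $\cS\in\cR$.

For $i=1,2$, given the level processes below $t_i$, the excursions of the level above $t_i$ form a Poisson process whose intensity is $\ell_{t_i}$ times It\^o's measure. Consequently, given $\cR$, the process $(R_t)_{t_1\le t\le t_2}$ is a Bessel bridge from $R_{t_1}$ to $R_{t_2}$.

If a stretch meets $O$, its \emph{core} is the part between its first and last times in $O$. The event $\Gamma'$ depends on the trajectories only through the unordered collection of cores. Two consecutive cores of one trajectory are separated by a gap, and this gap ends with a crossing. So on $\cS$ there are at most $L^5$ gaps, each of duration at least $m$.

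Given the level processes of all trajectories, the angular increments over the gaps are independent of each other, of the initial angles, and of the increments within the cores. On $\cS$, each has density $1+O(e^{-m/2})$ with respect to the uniform law on the circle. Let $\widetilde\PP$ be the joint law of $h$, the level processes and the cores when these increments are made exactly uniform. Since $L^5e^{-m/2}\to0$,
\begin{equation}\label{tilde}
\tfrac12\,\widetilde\PP\le\PP\le2\,\widetilde\PP\qquad\text{on }\cS .
\end{equation}

Under $\widetilde\PP$, the cores are obtained from $\cR$ by attaching independent Brownian angles with uniform starting points. Conditioning on the cores as well as on $\cR$ therefore does not change the law of $R$ on $[t_1,t_2]$. Condition also on $h|_O$, $h_{t_1}$ and $h_{t_2}$. By \eqref{pot}, the covariance of $h_t$ with any of these variables is affine in $t\in[t_1,t_2]$. So $(h_t)_{t_1\le t\le t_2}$ is now a Brownian bridge, independent of $R$. The conditioning determines $\Gamma'$, $\cS$ and the endpoint conditions in $\cM$. Assume that they all hold.

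By \eqref{girs}, the density of the Bessel bridge with respect to the Brownian bridge is proportional to $\exp(-\frac38\int R^{-2})\mathbf 1_{\{\min R>0\}}$. The normalizing constant is at least $c$. Indeed, by \eqref{ballot}, the Brownian bridge stays above the segment from $z/4$ to $1/2$ with probability at least $c$, and the integral is then bounded. So the law of $V/2$ on $[t_1,t_2]$ is at most $C$ times that of a Brownian bridge with endpoints at least $-m/2$. By \eqref{ballot}, the conditional probability of $\{\max_{[t_1,t_2]}V\le0\}$ is at most $Cm^2/L$.

Thus $\widetilde\PP(\cM\cap\Gamma')\le Cm^2L^{-1}\,\widetilde\PP(\cS\cap\Gamma')$. Applying \eqref{tilde} to both sides proves the lemma. \qed

\pf{\eqref{mom2}}
If both pairs are successful, then $\Gamma\cap\cM(x,T)\cap\cM(x',T')$ occurs.

If $m\le k\le T-m$, Lemma \ref{lem-two} alone gives \eqref{mom2}, since $e^{v_T(k)}=L^{-4}$ and $\kappa\sqrt{1+k\wedge j}\le C$.

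If $k>T-m$, then $B(x,k)\subset O(x,T)$, so $\Gamma$ is determined in $O(x,T)$. Lemmas \ref{lem-two} and \ref{lem-dec} give \eqref{mom2} with the factor
\[
\frac{m^2}{L}\cdot\frac{\sqrt m}{\sqrt L}\cdot L^2\cdot\frac mL\cdot e^{-(Q^2/2-2)\Delta}\le m^4L^{-1/2}e^{-c\Delta}.
\]

If $k<m$, then $\rho(x,x')>e^{-m-1}$, and $\partial B(x,k)$ is at $\rho$-distance at least $e^{-m}$ from both $x$ and $x'$. Hence $B(x',2m)\subset O(x,T)$ and $B(x,2m)\subset O(x',T')$. For $k\ge1$ the circle $\partial B(x,k)$ lies in both of these open sets, and for $k=0$ the condition on $V_k(x)$ is void. So $\Gamma\cap\cM(x',T')$ is determined in $O(x,T)$, and $\Gamma$ is determined in $O(x',T')$. Applying Lemma \ref{lem-dec} twice and then Lemma \ref{lem-two} gives \eqref{mom2} with the factor
\[
\Big(\frac{m^2}{L}\Big)^2\cdot\frac{\sqrt m}{L}\cdot L^2\cdot m\le m^6L^{-1}.
\]
This completes the proof of Lemma \ref{lem-mom}. \qed

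\section{Complements and open problems}\label{sec-compl}

\begin{enumerate}
\item Theorem \ref{thm-lqg} also gives the size of the largest hole left by the path.

\begin{corollary}\label{cor}
Let $r(t)=\sup_yD_\Phi(y,X[0,t])$. With probability tending to one as $t\to\infty$,
\[
\log\frac1{r(t)}=\frac{4-\gamma^2}{4d_\gamma}\sqrt{2\pi t}+\frac{4+\gamma^2}{16d_\gamma}\log t+O(\log\log t).
\]
On the Brownian sphere, $r(t)=e^{-\sqrt{2\pi t}/12}\,t^{-5/48}\,(\log t)^{O(1)}$.
\end{corollary}

\noindent{\bf Proof of Corollary \ref{cor}:}
We have $r(t)\le\eps$ if and only if $\cC_\eps\le t$. Apply \eqref{main} with $\log(1/\eps)$ equal to the two main terms above, plus or minus a large multiple of $\log\log t$. \qed

\medskip
\item Our error term is unbounded. Is $\sqrt{2\pi\cC_\eps}$, centered as in \eqref{main}, tight? By analogy with \cite{DRZ}, one may expect it to converge to a randomly shifted Gumbel law of scale $1/\beta$.

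\item Both coefficients in \eqref{main} diverge as $\gamma\uparrow2$, and our proof uses $Q>2$ in both bounds. We do not treat the critical surface.

\item Theorem \ref{thm-map} does not determine the time a random walk needs to visit every vertex of a large random planar map. Microscopic configurations of high effective resistance are invisible in the scaling limit, and they may change the leading constant. For which families of maps does the discrete constant agree with the continuum one?
\end{enumerate}

\end{document}
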